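\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\let\C\relax
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Abb}{\mathbb{A}}
\newcommand{\Hbb}{\mathbb{H}}
\newcommand{\Lbb}{\mathbb{L}}
\newcommand{\Mbb}{\mathbb{M}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Gcal}{\mathcal{G}}
\newcommand{\Ncal}{\mathcal{N}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Pcal}{\mathcal{P}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Hrm}{\mathrm{H}}
\newcommand{\Lrm}{\mathrm{L}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\afrak}{\mathfrak{a}}
\newcommand{\hfrak}{\mathfrak{h}}
\newcommand{\mfrak}{\mathfrak{m}}
\newcommand{\pfrak}{\mathfrak{p}}
\newcommand{\ol}{\overline}
\newcommand{\wt}{\widetilde}
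\newcommand{\alg}{\mathrm{alg}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\sign}{\mathrm{sign}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\hgt}{ht}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}

\title{Rational Cherednik algebras and Hilbert schemes: Cohen--Macaulay filtrations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
Ma proved that the algebraic and inductive filtrations agree on the finite-dimensional representation $\Lrm_{m/n}$ of the rational Cherednik algebra of $S_n$. We prove a derived form of this theorem. The sum of the spaces $\gr\Lrm_{m/n}$, over all $m>0$ in a residue class modulo $n$, is a Cohen--Macaulay module over the homogeneous coordinate ring of the Hilbert scheme. Each summand is the entire cohomology of a coherent sheaf tensored with the dual Procesi bundle. This proves a vanishing conjecture of Ma and implies the equality of the two filtrations. We also construct filtrations with the same properties on every simple module in category $\Ocal$, at every positive rational parameter. The proof degenerates the module to a sum of polynomial rings attached to the cones of a simplicial fan.
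\end{abstract}
\maketitle

\section{Introduction}
Khovanov--Rozansky homology is a triply graded link invariant whose Euler characteristic is the HOMFLY polynomial. For the $(m,n)$ torus knot, Gorsky, Oblomkov, Rasmussen and Shende \cite{gors} found two of the three gradings in representation theory. Let $\hfrak$ be the reflection representation of $W=S_n$, where $n\ge2$. Let $\Hrm_c$ be its rational Cherednik algebra, and let $\e,\e_-$ be the trivial and sign idempotents. If $c=m/n$ with $m>0$ coprime to $n$, then $\Hrm_c$ has a unique finite-dimensional simple module $\Lrm_c$. The graded multiplicities of the $\wedge^i\hfrak$ in $\Lrm_c$ give the HOMFLY polynomial, and \cite{gors} proposed that the third grading comes from a filtration. Two of their candidates matter here.
\begin{itemize}
\item The algebraic filtration $F^\alg$ is a reindexing of the power filtration
\[F^\afrak_j\Lrm_c=\{v\in\Lrm_c\mid \afrak^{j+1}v=0\},\qquad \afrak=(\C[\hfrak]^W_+)\subset\C[\hfrak].\]
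\item The inductive filtration $F^\ind$ starts from the trivial filtration on $\Lrm_{1/n}=\C$. It is transported along the flip $\e\Lrm_{m/n}\cong\e\Lrm_{n/m}$, and along the shift
\begin{equation}\label{shiftL}
\Lrm_{c+1}\cong\Hrm_{c+1}\e_-\otimes_{\e\Hrm_c\e}\e\Lrm_c
\end{equation}
by means of the tensor product filtration.
\end{itemize}
\begin{thm}[Ma \cite{ma}]\label{mathm}
One has $F^\alg=F^\ind$ on $\Lrm_{m/n}$ for $m>n$, and on $\e\Lrm_{m/n}$ for all $m>0$.
\end{thm}
The content of this theorem is that \eqref{shiftL} respects $F^\afrak$. On associated graded modules this is a surjectivity statement: $\gr\Lrm_{c+1}$ is generated by $\gr\e\Lrm_c$.

The Hilbert scheme $\Hilb$ of $n$ points in the plane suggests a stronger statement. Write $\C[x,y]=\C[x_1,\dots,x_n,y_1,\dots,y_n]$. Let $A^0$ be the ring of $W$-invariants, $A^1$ the space of alternating polynomials, and $A^l$ the span of the products of $l$ elements of $A^1$. Then $\Hilb=\Proj\Abb$ for $\Abb=\bigoplus_{l\ge0}A^l$. Let $\Pcal$ be the Procesi bundle. By \cite{bkr,haiman1,haiman2}, the functor
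\[\Psi=R\Gamma(\Pcal^\vee\otimes-):D^b(\mathrm{Coh}\,\Hilb)\to D^b(\C[x,y]\rtimes W\text{-mod})\]
is an equivalence. In \cite{ma2}, Ma identifies $F^\afrak$ with a Hodge filtration, computes the character of $\gr\Lrm_{m/n}$, and attaches to $\Lrm_{m/n}$ a coherent sheaf $\Fcal_{m/n}$ on $\Hilb$.
\begin{conj}[{\cite[Conjecture 1.1]{ma2}}]\label{maconj}
For $i>0$ one has $H^i(\Hilb,\Pcal^\vee\otimes\Fcal_{m/n})=0$, and $H^0(\Hilb,\Pcal^\vee\otimes\Fcal_{m/n})\cong\gr\Lrm_{m/n}$ as bigraded $\C[\hfrak\oplus\hfrak^*]\rtimes W$-modules.
\end{conj}
The conjecture is proved in \cite{ma2} for the hook isotypic components, and for $m\gg0$. The case $m\equiv1 \pmod n$ goes back to Haiman \cite{haiman2} and Gordon--Stafford \cite{gs}. Our main theorem covers all $m$ and all isotypic components.

\begin{thm}\label{main}
Let $c=m/n$ with $0<m<n$ coprime to $n$, and filter each $\Lrm_{c+k}$, $k\geq 0$, by $F^\afrak$.
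\begin{enumerate}[(1)]
\item The sum $\bigoplus_{k\ge0}\gr\Lrm_{c+k}$ is a finitely generated Cohen--Macaulay $\Abb$-module of dimension $n$.
\item Let $\Fcal$ be the sheaf associated to $\bigoplus_{k\ge0}\gr\e\Lrm_{c+k}$. For every $k\ge0$,
\[H^i(\Hilb,\Pcal^\vee\otimes\Fcal(k))\cong\begin{cases}\gr\Lrm_{c+k}&i=0,\\0&i>0,\end{cases}\]
as bigraded $\C[x,y]\rtimes W$-modules, where $\sum x_i$ and $\sum y_i$ act by zero.
\item The filtration on $\Lrm_{c+k+1}$ is the tensor product of the order filtration on $\Hrm_{c+k+1}\e_-$ and the filtration on $\e\Lrm_{c+k}$.
\end{enumerate}
In particular, Conjecture \ref{maconj} holds for all coprime $m,n$.
\end{thm}
Here $a\in A^1$ acts on invariants by $v\mapsto a\otimes v$, through \eqref{shiftL}. The extension of this action to the whole module is part of the construction. Part (3) is Theorem \ref{mathm}, and we deduce it from (2). Part (2) says that the derived shift functor $\Psi\circ(\Ocal(1)\otimes-)\circ\Psi^{-1}$ sends $\gr\Lrm_{c+k}$ to $\gr\Lrm_{c+k+1}$.

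Filtrations with these properties exist without any assumption of coprimality or finite dimension. Let $\Hbb_c$ be the rational Cherednik algebra of $W$ acting on $\C^n$, and let $\Ocal_c$ be its category $\Ocal$.

\begin{thm}\label{general}
Let $0<c\le1$ be rational. Let $\Lbb_0$ be any simple object of $\Ocal_c$, and let $\Lbb_k\in\Ocal_{c+k}$ be its successive shifts. The $\Lbb_k$ admit good filtrations, compatible with the order filtration and the Euler grading, with the following properties.
\begin{enumerate}[(1)]
\item The sum $\Mbb=\bigoplus_{k\ge0}\gr\Lbb_k$ is a finitely generated Cohen--Macaulay $\Abb$-module of dimension $n+1$.
\item If $\Fcal$ is the sheaf associated to $\e\Mbb$, then $\Psi(\Fcal(k))\cong\gr\Lbb_k$ for all $k\ge0$, compatibly with the bigradings.
\item The filtration on $\Lbb_{k+1}$ is the tensor product filtration induced from $\e\Lbb_k$.
\end{enumerate}
\end{thm}
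Every simple object of category $\Ocal$ at a positive rational parameter occurs as some $\Lbb_k$.

\subsection{Proof strategy}
In Section \ref{sec:walls} we realize the algebras $\Hbb_{c+k}$ and the shift operators inside one category of wall-crossing operators on $\R^{n+1}$. The last coordinate records $k$. In Section \ref{sec:filtration} we induce the whole sequence $(\Lbb_k)$ from a finite-dimensional graded module placed at a point $o\in\R^{n+1}$. This defines the filtrations. It also decomposes $\Mbb$ into pieces indexed by points of finitely many translates of $\Z^{n+1}$.

The main step is in Section \ref{sec:CM}. We filter $\Mbb$ by a convex piecewise linear distance from $o$. To leading order, certain elements of $A^0$ and $A^1$ translate the indexing points along the rays of a simplicial fan. So $\Mbb$ degenerates to a sum of polynomial rings, whose generators lie in the fundamental parallelepipeds of the cones. This gives both the Cohen--Macaulay property and the vanishing.

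Section \ref{sec:procesi} brings in the Procesi bundle and completes the proof of Theorem \ref{general}. In Section \ref{sec:finish} we treat $\Lrm_c$. There the support is irreducible, so the Vandermonde determinant acts injectively, and this forces the filtration to be $F^\afrak$.

\subsection{Remarks}
The category of Section \ref{sec:walls} is a version of Webster's extended Braverman--Finkelberg--Nakajima category \cite{webster1}. Its basis theorem and the description of simple modules by a local graded algebra are also due to Webster \cite{webster1,webster2}. We prove the forms that we need. Summing over all shifts is the construction of Gordon and Stafford \cite{gs}; see \cite{gko} for its analogue for affine Springer fibers. Our degeneration is modeled on the filtration of Coulomb branch algebras in \cite{bfn} and on the pavings of \cite{gkm}. The use of curvilinear ideals in Section \ref{sec:finish} follows Haiman's proof of the operator theorem \cite{haiman2}.

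Parts (1)--(3) use neither Theorem \ref{mathm} nor Hodge theory. Part (3) uses two results of Boixeda Alvarez and Losev \cite{bl}. We use \cite{ma2} only to match our sheaf with $\Fcal_{m/n}$.

Boixeda Alvarez, Hameister and Ma \cite{bhm} study Hodge filtrations on minimally supported modules. They prove vanishing for the hook components and conjecture it in general. We do not compare their filtrations with those of Theorem \ref{general}, so we do not claim their conjecture in the non-coprime case.

Standing conventions are marked with $\spadesuit$.

\section{Rational Cherednik algebras and wall-crossing operators}\label{sec:walls}
\subsection{Rational Cherednik algebras}\label{sec:rca}
The algebra $\Hbb_c$ is generated by $\C[x]\rtimes W$ and $\C[y]\rtimes W$, with a common copy of $W$, subject to the following relations at $\hbar=1$:
\begin{equation}\label{relations}
[y_i,x_j]=c\,(ij)\quad(i\ne j),\qquad [y_i,x_i]=\hbar-c\sum_{j\ne i}(ij).
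\end{equation}
It is the tensor product of $\Hrm_c$ and the Weyl algebra generated by $X=\sum x_i$ and $Y=\sum y_i$. The order filtration puts the $y_i$ in degree $1$ and $\C[x]\rtimes W$ in degree $0$. The category $\Ocal_c$ consists of the finitely generated modules on which the $y_i$ act locally nilpotently.

The algebra $\e\Hbb_c\e$ is generated by the elements $f\e$ with $f\in\C[x]^W\cup\C[y]^W$, and $f\e\mapsto f\e_-$ defines the shift isomorphism $\e\Hbb_c\e\cong\e_-\Hbb_{c+1}\e_-$ \cite[\S4]{beg}. For $c>0$, by \cite[Corollary 4.2]{be} and its twist by the sign character,
\begin{equation}\label{morita}
\Hbb_c\e\Hbb_c=\Hbb_c,\qquad \Hbb_{c+1}\e_-\Hbb_{c+1}=\Hbb_{c+1}.
\end{equation}
Thus the shift $\Lbb\mapsto\Hbb_{c+1}\e_-\otimes_{\e\Hbb_c\e}\e\Lbb$ is an equivalence $\Ocal_c\to\Ocal_{c+1}$.

\subsection{Walls}
Let $E=\R^{n+1}$, with coordinates $\xi_1,\dots,\xi_n,\kappa$. We call $\kappa(p)$ the \emph{level} of $p\in E$. Put $P=\C[\xi_1,\dots,\xi_n,\kappa,\hbar]$, and view its elements as functions on $E$ by setting $\hbar=1$. The group $\wt W=\Z^n\rtimes W$ acts on the first $n$ coordinates of $E$. It acts compatibly on $P$, with the translation $t_\mu$ sending $\xi_i$ to $\xi_i-\mu_i\hbar$.

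We work in $\Frac(P)\rtimes\wt W$. The \emph{support} of $\sum a_ww$ is the set of $w$ with $a_w\neq0$. We give $\xi_i,\kappa,\hbar$ the bidegree $(1,1)$, and $t_\mu w$, for $w\in W$, the bidegree $(\sum\mu_i,0)$.

Consider two families of linear forms, where $i\ne j$ and $a\in\Z$:
\[\text{\emph{roots}:}\quad \xi_i-\xi_j+a\hbar;\qquad\qquad \text{\emph{matter forms}:}\quad \xi_i-\xi_j+\kappa+a\hbar,\quad \xi_i+a\hbar.\]
Their zero sets in $E$ are the \emph{walls}. They form a locally finite $\wt W$-stable arrangement. A point is \emph{generic} if it lies on no wall. The group $\wt W$ acts freely on generic points.

$\spadesuit$ The letter $\beta$ always denotes a root, and $\chi$ a matter form.

For generic $p,q$, put
\[\rho(q,p)=\prod_{\chi(q)>0>\chi(p)}\chi,\qquad \gamma(q,p)=\frac{\rho(q,p)}{\rho(p,q)},\qquad \varepsilon(q,p)=\rho(q,p)\prod_{\beta(q)>0>\beta(p)}\beta^{-1}.\]
These expressions are $\wt W$-equivariant, and $\gamma(r,q)\gamma(q,p)=\gamma(r,p)$. Let $\Ncal$ be the nil-Hecke algebra generated by $P$, $\wt W$ and the operators $\partial_\beta=\beta^{-1}(1-s_\beta)$.

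\begin{defn}
For generic $p,q$, the space of morphisms from $p$ to $q$ is
\[\Ccal(q,p)=\Big\{a=\sum a_ww\in\Ncal\ \Big|\ a^\dagger:=\sum a_w\gamma(q,wp)^{-1}w\in\Ncal\Big\}.\]
\end{defn}
The cocycle identity gives $(ab)^\dagger=a^\dagger b^\dagger$, so $\Ccal$ is a category. The space $\Ccal(q,p)$ depends only on the chambers of $p$ and $q$. Clearly $P\subset\Ccal(p,p)$, $w\in\Ccal(wp,p)$ and $\rho(q,p)\in\Ccal(q,p)$. Suppose that the only wall between $p$ and $q$ is that of a root $\beta$, with $\beta(q)>0$. Then $s_\beta p$ lies in the chamber of $q$, so $\partial_\beta\in\Ccal(q,p)$.

\subsection{A triangular basis}
Choose a gallery of chambers from $p$ to $q$ which is \emph{minimal}, meaning that it crosses no wall twice. Along it, compose the operators $\rho$ at the matter walls and $\partial_\beta$ at the root walls. Call the result $b(q,p)\in\Ccal(q,p)$.

Attach to the pair $(q,p)$ the order on $\wt W$ generated by the relations $s_\beta w<w$, where $\beta$ separates $wp$ from $q$.

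\begin{lem}\label{basis}
For any choices of minimal galleries, the elements $b_w=b(q,wp)w$, $w\in\wt W$, form a basis of $\Ccal(q,p)$ as a left and as a right $P$-module. Moreover,
\[b_w=\varepsilon(q,wp)\,w+(\text{terms supported on elements }v<w).\]
\end{lem}
\begin{proof}
Multiplying on both sides by elements of $\wt W$, we may assume that $p$ and $q$ lie in the fundamental alcove of the root arrangement. The order is then the Bruhat order. Recall from \cite{kk} that $\Ncal$ has a left $P$-basis $\{\partial_w\}$, where $\partial_w$ is the product of divided differences along a reduced expression of $w$, followed by the length zero part of $w$. The element $\partial_w$ is supported on $\{v\le w\}$. Its coefficient of $w$ is $\pm\prod\beta^{-1}$, the product being over the root walls between $wp$ and $q$.

The root walls of a minimal gallery from $wp$ to $q$ give a reduced expression of $w$. Hence
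\[b_w\in\pm\rho(q,wp)\partial_w+\sum_{v<w}P\partial_v.\]
Its coefficient of $w$ comes from the term $\beta^{-1}$ of each $\partial_\beta$. This proves the formula and linear independence.

Let $a\in\Ccal(q,p)$, let $w$ be maximal in its support, and let $f\in P$ be the coefficient of $\partial_w$ in $a$. The coefficient of $\partial_w$ in $a^\dagger$ is $f\rho(wp,q)/\rho(q,wp)$, and it lies in $P$. The two polynomials $\rho$ are coprime, so $\rho(q,wp)$ divides $f$. We can therefore remove $w$ from the support by subtracting a multiple of $b_w$, and spanning follows by induction. The statement about right modules follows because $b_wf-w(f)b_w$ is supported strictly below $w$.
\end{proof}

The denominators occurring in $\Ncal$ are products of roots. So we can set $\hbar=\kappa=0$, which gives a homomorphism $a\mapsto\ol a$ from $\Ncal$ to $\C(\xi)\rtimes\wt W$. The leading coefficients $\ol\varepsilon(q,wp)$ are nonzero. Hence the image $\ol\Ccal(q,p)$ is isomorphic to $\Ccal(q,p)/(\hbar,\kappa)$, and has the triangular $\C[\xi]$-basis $\{\ol b_w\}$.

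$\spadesuit$ We embed $\C(\xi)\rtimes\wt W$ in $\C(x,y)\rtimes W$ by $\xi_i\mapsto x_iy_i$ and $t_\mu\mapsto x^\mu$.

\subsection{The Cherednik algebra as an endomorphism algebra}
Fix $\eta\in\Q^n$ with $0>\eta_1>\dots>\eta_n>-1$. For $k\in\Z$, put
\[p_k=(\eta,k)\in E,\qquad \mathbf c_k=k\hbar-\kappa\in P.\]
The chamber of $p_k$ does not depend on $\eta$. Extend the indices by $\xi_{i+n}=\xi_i-\hbar$, and let $s_i,\partial_i$ be attached to the root $\alpha_i=\xi_i-\xi_{i+1}$. Let $\omega=(1\,2\cdots n)$ and $\pi=t_{(1,0,\dots,0)}\omega$, so that $\pi\xi_i=\xi_{i+1}\pi$.

\begin{prop}\label{cherednik}
The algebra over $\C[\hbar,\kappa]$ defined by \eqref{relations}, with $c$ replaced by $\mathbf c_k$, is isomorphic to $\Ccal(p_k,p_k)$ via
\[(i,i+1)\mapsto\sigma_i:=s_i+\mathbf c_k\partial_i,\qquad x_1\omega\mapsto\pi,\qquad \omega^{-1}y_1\mapsto\lambda:=\pi^{-1}\xi_1,\qquad x_iy_i-\mathbf c_k\sum_{j<i}(ij)\mapsto\xi_i.\]
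The elements $x_i$ and $y_i$ have bidegrees $(1,0)$ and $(0,1)$, and $\ol\Ccal(p_k,p_k)=\C[x,y]\rtimes W$.
\end{prop}
\begin{proof}
The $\xi_i$ and $\sigma_i$ satisfy the degenerate affine Hecke relations, and conjugation by $\pi$ raises their indices by one. We also have $\lambda^2=\pi^{-2}\xi_1\xi_2$ and
\[\pi\lambda=\xi_1,\qquad\lambda\pi=\xi_n+\hbar,\qquad \lambda\sigma_1\pi-\pi\sigma_{n-1}\lambda=\xi_0\sigma_0-\sigma_0\xi_1=\mathbf c_k.\]
These identities give the defining relations of the Cherednik algebra in the listed generators \cite[Theorem 3.4]{gsv}; see also \cite{webster2}. So we have a homomorphism to $\Ncal$.

The walls cut the hyperplane $\kappa=k$ into simplices, which $\wt W$ permutes simply transitively. The neighbors of the simplex containing $p_k$ are its images under $s_1,\dots,s_{n-1},\pi,\pi^{-1}$. A single wall separates $\pi^{\pm1}p_k$ from $p_k$, and we find $b_\pi=\pi$ and $b_{\pi^{-1}}=(\xi_n+\hbar)\pi^{-1}=\lambda$. A path from $s_ip_k$ to $p_k$ running slightly above level $k$ crosses the walls of $\alpha_i-\mathbf c_k$, $\alpha_i$ and $-\alpha_i-\mathbf c_k$, in this order. It gives
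\[b_{s_i}=\partial_i(\alpha_i-\mathbf c_k)s_i=1+\sigma_i.\]
A minimal gallery of simplices, refined in this way, is a minimal gallery in $E$. So every $b_w$ can be chosen to be a product of these elements. By Lemma \ref{basis}, the image of our homomorphism is $\Ccal(p_k,p_k)$.

Modulo $(\hbar,\kappa)$ the homomorphism is the inclusion of $\C[x,y]\rtimes W$ in $\C(x,y)\rtimes W$. Since $\Ccal(p_k,p_k)$ is free over $\C[\hbar,\kappa]$, the kernel vanishes by the graded Nakayama lemma.
\end{proof}

\subsection{Shift operators and alternating polynomials}
Products over $\alpha$ below run over the roots $\xi_i-\xi_j$ with $1\le i<j\le n$. Put $\Delta=\prod\alpha$ and $D=\frac1{n!}\Delta^{-1}\sum_{w\in W}\sign(w)w\in\Ncal$. For a given $k$, define
\[\iota=\prod(\alpha-\mathbf c_{k+1})\cdot D\cdot\prod(\alpha+\mathbf c_k).\]

\begin{lem}\label{shift}
We have $\iota\in\Ccal(p_{k+1},p_k)$ and $D\in\Ccal(p_k,p_{k+1})$. They satisfy $D\iota=\e$, $\iota D=\e_-$, $\iota=\e_-\iota\e$ and $\ol\iota=\Delta\e$. Moreover, $\iota f=f\iota$ for $f\in\C[x]^W\cup\C[y]^W$.
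\end{lem}
\begin{proof}
Take a generic point $r$ very close to $(-\frac12,\dots,-\frac12,k+\frac12)$. No matter wall separates two points of $Wr$, so $D\in\Ccal(r,r)$. The first assertion now follows from
\[\rho(r,p_k)=\pm\prod(\alpha+\mathbf c_k),\qquad\rho(p_{k+1},r)=\prod(\alpha-\mathbf c_{k+1}),\qquad\rho(p_k,r)=\rho(r,p_{k+1})=1.\]
The idempotents of the group generated by $\sigma_1,\dots,\sigma_{n-1}\in\Ccal(p_k,p_k)$ are given by the standard formulas $\e=D\prod(\alpha+\mathbf c_k)$ and $\e_-=\prod(\alpha-\mathbf c_k)D$. Also $D\prod(\alpha+z)D=D$ for $z\in\C[\hbar,\kappa]$, because $D$ sends this product to $1$. The four identities follow.

Let $f$ be homogeneous of degree $d$. The element $\iota fD-f\e_-$ of $\Ccal(p_{k+1},p_{k+1})$ vanishes modulo $(\hbar,\kappa)$, and it has bidegree $(d,0)$ or $(0,d)$. By Proposition \ref{cherednik}, both degrees of a nonzero homogeneous element of the ideal $(\hbar,\kappa)$ are positive. So $\iota fD=f\e_-$. Multiplying on the right by $\iota$ gives $\iota f=f\iota$.
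\end{proof}

Put $B_l=\ol\Ccal(p_{k+l},p_k)\subset\C(x,y)\rtimes W$. This space does not depend on $k$, because the substitution $\kappa\mapsto\kappa-\hbar$ permutes the matter forms and is trivial modulo $\hbar$. Thus $\bigoplus_{l\ge0}B_l$ is a graded ring, with $B_0=\C[x,y]\rtimes W$ and $\Delta\e\in B_1$.

\begin{lem}\label{alternants}
The assignment $A^l\ni a\mapsto\Delta^la$ is a homomorphism from $\Abb$ to the center of $\bigoplus_lB_l$.
\end{lem}
\begin{proof}
The element $\Delta^la$ is $W$-invariant, hence central in $\C(x,y)\rtimes W$. It suffices to show $\Delta a\in B_1$ for $a\in A^1$. We know that $\Delta B_0\e B_0=B_0\Delta\e B_0\subset B_1$.

Write $z_i=(x_i,y_i)$, and choose a polynomial $h_{ij}$ in two variables for each $i<j$. Expand
\[n!\prod_{i<j}\big(h_{ij}(z_i)-h_{ij}(z'_j)\big)=\sum_\nu f_\nu(z)g_\nu(z').\]
If $w\in W$ is not the identity, then $w(j)<j$ for some $j$, so the product vanishes at $z'=(z_{w(1)},\dots,z_{w(n)})$. Therefore
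\begin{equation}\label{interpolation}
\sum_\nu f_\nu\,\e\,g_\nu=\prod_{i<j}\big(h_{ij}(z_i)-h_{ij}(z_j)\big).
\end{equation}
Fix one pair $i<j$. Take $h_{ij}$ to be either coordinate, and take the product of the two coordinates for all other pairs. Since $a\in(x_i-x_j,y_i-y_j)$, we obtain $\frac{\Delta}{\xi_i-\xi_j}\,a\in B_0\e B_0$. Hence $\frac{\Delta}{\xi_i-\xi_j}\cdot\Delta a\in B_1$ for every pair. The polynomials $\Delta/(\xi_i-\xi_j)$ have no common factor, and $B_1$ is free over $\C[\xi]$. So $\Delta a\in B_1$.
\end{proof}

\section{Filtrations on simple modules}\label{sec:filtration}
$\spadesuit$ From now on $0<c\le1$ is rational, and $o\in E$ is a rational point of level $-c$.

\subsection{Induction from a point}
Call a wall \emph{local} if it contains $o$. The stabilizer $W_o\subset\wt W$ is the finite group generated by the reflections in the local root walls. Choose a finite set $\Lambda$ consisting of one point in each chamber whose closure contains $o$. For generic $q$, let $q^\circ\in\Lambda$ be the point which no local wall separates from $q$. Two points of $W_o\Lambda$ are separated only by local walls.

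Let $P_o\subset P$ be the subalgebra generated by the linear forms vanishing at $o$, so that $P=P_o[\hbar]$. Define the local algebra
\[R=\bigoplus_{r',r\in\Lambda}1_{r'}R1_r,\qquad 1_{r'}R1_r=\Ccal(r',r)\cap\big(\Frac(P_o)\rtimes W_o\big).\]
The elements $b(r',gr)g$, $g\in W_o$, involve only local walls. By Lemma \ref{basis}, they form a left and a right $P_o$-basis of $1_{r'}R1_r$. The algebra $R$ lives in bidegrees $(d,d)$, and we grade its modules in the same way.

Fix a connected component $E^+$ of the complement of the local root walls. For generic $p$, put $Q(p)=\wt Wp\cap E^+$. For $q\in Q(p)$, let $w_q\in\wt W$ be the element with $w_qq=p$. The $w_q$ are representatives of $\wt W/W_o$.

Let $V$ be a finite-dimensional graded $R$-module killed by $\kappa+c\hbar$. Define a bigraded $\Ccal$-module by
\[M_V(p)=\Big(\bigoplus_{r\in\Lambda}\Ccal(p,r)\Big)\otimes_RV.\]
For $q\in Q(p)$ and $v\in V_q:=1_{q^\circ}V$, write $[q,v]=w_qb(q,q^\circ)\otimes v$.

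\begin{lem}\label{induced}
The maps $v\mapsto[q,v]$ give an isomorphism $\bigoplus_{q\in Q(p)}\C[\hbar]\otimes V_q\cong M_V(p)$. In particular, $M_V(p)$ is exact in $V$.
\end{lem}
\begin{proof}
Let $r\in\Lambda$ and $g\in W_o$. A minimal gallery from $gr$ to $q^\circ$ crosses only local walls, and one from $q^\circ$ to $q$ crosses none. Their concatenation is therefore minimal. So in Lemma \ref{basis} we may take
\begin{equation}\label{factored}
b_{w_qg}=w_qb(q,q^\circ)\cdot b(q^\circ,gr)g.
\end{equation}
Thus $\bigoplus_r\Ccal(p,r)\cong\bigoplus_q\C[\hbar]\otimes1_{q^\circ}R$ as a right $R$-module, with generators $w_qb(q,q^\circ)$.
\end{proof}

Put $M^1_V=M_V/(\hbar-1)$ and $\ol M_V=M_V/\hbar$. On $M_V$ we have $\mathbf c_k=(c+k)\hbar$, so $M_V^1(p_k)$ is an $\Hbb_{c+k}$-module. It is graded by the difference of the two degrees. It is filtered by the images $F_j$ of the elements of second degree at most $j$, compatibly with the order filtration. Since $M_V(p_k)$ is free over $\C[\hbar]$, we have $\gr^FM^1_V(p_k)=\ol M_V(p_k)$.

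\subsection{The height filtration}
Let $\Sigma_0$ be the complete fan in the vector space $E$ cut out by the linear forms $\kappa$, $\xi_i$, $\xi_i-\xi_j$ and $\xi_i-\xi_j+\kappa$, for $i\ne j$. These include the linear parts of all roots and matter forms.

\begin{lem}\label{fan}
There are a $W$-stable simplicial refinement $\Sigma$ of $\Sigma_0$ and a $W$-invariant function $\phi:E\to\R$ with the following properties.
\begin{enumerate}[(a)]
\item The primitive integer generator of each ray of $\Sigma$ has level $0$ or $\pm1$.
\item The function $\phi$ is positive away from $0$, and is linear with rational coefficients on each cone of $\Sigma$.
\item One has $\phi(u+u')\le\phi(u)+\phi(u')$, with equality exactly when $u,u'$ lie in a common cone of $\Sigma$.
\end{enumerate}
\end{lem}
\begin{proof}
The point of level $\pm1$ on a ray of $\Sigma_0$ is the unique solution of a system of equations of the forms $\xi_i=0$ and $\xi_i-\xi_j=a$, with $a\in\{0,\pm1\}$. Such a solution is integral, so $\Sigma_0$ satisfies (a). The sum $\phi_0$ of the absolute values of the defining forms satisfies (b) and (c) for $\Sigma_0$.

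Assign a generic rational number to each $W$-orbit of ray generators. A cone of $\Sigma_0$ lies in a closed Weyl chamber, so its rays lie in distinct orbits. The chosen numbers therefore define compatible regular triangulations of all cones, without new rays. Let $\Sigma$ be the resulting fan, and let $\psi$ be the piecewise linear function on $\Sigma$ with the chosen values. Then $\phi=\phi_0+t\psi$ works for small rational $t>0$.
\end{proof}

For generic $p$, define the \emph{height} of $w\in\wt W$ as $\hgt_p(w)=\phi(p-wo)$. It is constant on the cosets $wW_o$, and $\hgt_p(w_q)=\phi(q-o)$.

\begin{lem}\label{height}
Let $r\in\Lambda$, and suppose that $g<w$ in the order attached to $(p,r)$. Then $\hgt_p(g)\le\hgt_p(w)$. If $w=w_q$ and $r=q^\circ$, the inequality is strict.
\end{lem}
\begin{proof}
It suffices to treat one step $g=s_\beta w$, with $\beta(p)>0>\beta(wr)$. Then $\beta(wo)\le0$. Let $\alpha$ be the linear part of $\beta$, and put $z=p-wo$, so that $\alpha(z)>0$. We have
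\[p-go=(1-t)z+t\,s_\alpha z,\qquad t=-\beta(wo)/\alpha(z)\in[0,1).\]
The vectors $z$ and $s_\alpha z$ have the same value of $\phi$ and lie in no common cone. So $\phi(p-go)\le\phi(z)$, strictly unless $\beta(wo)=0$. If $w=w_q$ and $r=q^\circ$, then the wall of $w^{-1}\beta$ separates $q^\circ$ from $q$. It is therefore not local, and $\beta(wo)\neq0$.
\end{proof}

Let $G_{\le t}\subset M_V(p)$ be the $\C[\hbar]$-span of the $[q,v]$ with $\phi(q-o)\le t$, and define $G_{<t}$ likewise. We use the same notation in $M^1_V(p)$ and $\ol M_V(p)$. By Lemma \ref{height}, the elements of height less than $t$ form a lower set in $\wt W$. Expanding in the triangular basis \eqref{factored}, we obtain the following.

\begin{coro}\label{lower}
Let $a$ lie in $\Ccal(p,r)$ or in $\ol\Ccal(p,r)$, and let $v\in1_rV$. If $a$ is supported in heights less than $t$, then $a\otimes v\in G_{<t}$. \qed
\end{coro}

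\subsection{Simple modules}
\begin{prop}\label{simple}
Let $(\Lbb_k)$ be as in Theorem \ref{general}. There are $o$ and $V$ such that $\Lbb_k\cong M^1_V(p_k)$ for all $k\ge0$, and such that $\iota$ induces the canonical map $\e\Lbb_k\to\e_-\Lbb_{k+1}$.
\end{prop}
\begin{proof}
We first describe the weights of $N=M_V^1$ for arbitrary $o$ and $V$. Let $N(p)_z$ be the generalized eigenspace of $P$ at $z\in E$. For $f\in P$, Lemma \ref{height} and Corollary \ref{lower} give
\[f\,[q,v]\equiv[q,w_q^{-1}(f)v]\pmod{G_{<\phi(q-o)}}.\]
The elements of positive degree in $P_o$ act nilpotently on $V$. Hence $N(p)$ is the direct sum of the spaces $N(p)_{w_qo}$, and these have dimension $\dim V_q$.

For $p=r\in\Lambda$, take the $q$ with $w_q\in W_o$. Then $b(q,q^\circ)=1$, and $[q,V_q]=1\otimes1_rV$. This space is $P$-stable of weight $o$, so it equals $N(r)_o$. Thus $\bigoplus_{r\in\Lambda}N(r)_o=V$.

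The morphisms $\rho(q,q^\circ)$ and $\rho(q^\circ,q)$ commute with $P$, and their product does not vanish at $o$. So morphisms of $\Ccal$ induce isomorphisms
\[N(p)_{w_qo}\cong N(q)_o\cong N(q^\circ)_o.\]
Consequently, every nonzero $\Ccal$-submodule of $N$ meets $V$. If $V$ is simple, it follows that $N$ is a simple $\Ccal$-module, and so each $N(p)$ is zero or simple over $\Ccal(p,p)$.

Now consider $\Lbb_0$. On its lowest weight space, $\xi_i$ acts as $-c\sum_{j<i}(ij)$. Jucys--Murphy elements have integer eigenvalues, so $P$ has an eigenvector in $\Lbb_0$ whose weight is a rational point $o$ of level $-c$. Let $\C_o$ be the corresponding $P$-module, on which $\hbar=1$. Then $\Lbb_0$ is a quotient of
\[\Ccal(p_0,p_0)\otimes_P\C_o\cong\Ccal(p_0,p_0^\circ)\otimes_P\C_o=M^1_U(p_0),\qquad U=R1_{p_0^\circ}\otimes_{P_o}\C.\]
The isomorphism is right multiplication by $\rho(p_0,p_0^\circ)$. The module $U$ is finite-dimensional and graded, so it has a composition series by graded submodules. By exactness, $M^1_U(p_0)$ has a finite filtration whose quotients are of the form $M^1_V(p_0)$, with $V$ simple and graded. Each quotient is zero or simple, so one of them is $\Lbb_0$.

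Take this $V$. By Lemma \ref{shift}, $\iota$ is a bijection $\e N(p_k)\to\e_-N(p_{k+1})$ compatible with the shift isomorphism. By \eqref{morita}, $N(p_{k+1})$ is the shift of $N(p_k)$.
\end{proof}

This defines the filtrations $F$ of Theorem \ref{general}. By Schur's lemma, the grading on $M_V^1(p_k)$ is the Euler grading up to a constant.

$\spadesuit$ We fix these $o$ and $V$. We lower the bidegrees on $M_V(p_k)$ by $k\deg\Delta$, so that $\iota$ and $D$ have bidegree zero. Then $\iota:\e\Lbb_k\to\e_-\Lbb_{k+1}$ is an isomorphism of filtered spaces. The sum
\[\Mbb=\bigoplus_{k\ge0}\Mbb_k,\qquad\Mbb_k=\ol M_V(p_k)=\gr\Lbb_k,\]
is a module over $\bigoplus_l B_l$. By Lemma \ref{alternants} it is an $\Abb$-module, compatibly with all gradings. We write this action as $a*v$. For $a\in A^1$ and $v\in\e\Mbb$, we have $a*v=a\,\ol\iota(v)$.

\begin{ex}
Let $n=2$, $c=\frac12$ and $\Lbb_0=\Lrm_{1/2}\otimes\C[X]$. Then $o=(0,-\frac12,-\frac12)$ lies on three walls. The module $V$ is one-dimensional, and $V_q\ne0$ exactly on the cone
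\[\xi_1<0,\qquad-\kappa<\xi_1-\xi_2<\kappa+1.\]
At level $k$ this cone meets $2k+1=\dim\Lrm_{k+1/2}$ of the strips $j<\xi_1-\xi_2<j+1$.
\end{ex}

\section{The Cohen--Macaulay property}\label{sec:CM}
Put $Q=\bigsqcup_{k\ge0}Q(p_k)$. For $q\in Q(p_k)$, the vector $q-o$ has level $c+k>0$.

$\spadesuit$ We choose $\eta$ so that, for every $q\in Q$, the vector $q-o$ lies in the interior of a maximal cone $K(q)$ of $\Sigma$. This is possible: $\Sigma$ is a finite rational fan, $o$ is rational and $Q\subset Wp_0+\Z^{n+1}$, so $\eta$ need only avoid a locally finite family of hyperplanes. Moving $\eta$ does not change $\Mbb$.

\subsection{Leading terms}
For an integer vector $u=(\mu,l)\in E$ with $l\in\{0,1\}$, put
\[f_u=\prod_{\mu_i>0}y_i^{\mu_i}\prod_{\mu_i<0}x_i^{-\mu_i}\prod_{i<j,\ \mu_i=\mu_j}(\xi_i-\xi_j)^l.\]
The stabilizer $W_u$ acts on $f_u$ by $\sign^l$. So we can define
\[a_u=\sum_{w\in W/W_u}\sign(w)^l\,w(f_u)=\sum_{u'\in Wu}\pm f_{u'}\ \in A^l.\]

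\begin{lem}\label{count}
For every generic $q$, one has $\Delta^lf_u=\pm\,t_{-\mu}\,\ol\varepsilon(q+u,q)$.
\end{lem}
\begin{proof}
We count the forms which are negative at $q$ and positive at $q+u$. There are $\max(\mu_i,0)$ matter forms with linear part $\xi_i$, and $\max(\mu_i-\mu_j+l,0)$ with linear part $\xi_i-\xi_j+\kappa$. There are $d=|\mu_i-\mu_j|$ roots with linear part $\pm(\xi_i-\xi_j)$. So the exponent of $\xi_i-\xi_j$ in $\ol\varepsilon(q+u,q)$ is
\[(d+l)+\max(l-d,0)-d=l+\max(l-d,0).\]
This is $2l$ if $\mu_i=\mu_j$, and $l$ otherwise. It remains to use $t_{-\mu}=x^{-\mu}$ and $\xi_i=x_iy_i$.
\end{proof}

A cone of $\Sigma$ lies in a closed Weyl chamber, so it contains at most one point of $Wu$.

\begin{prop}\label{leading}
Let $q\in Q$ and $v\in V_q$, and put $t=\phi(q-o)+\phi(u)$. Modulo $G_{<t}$,
\[a_u*[q,v]\equiv\begin{cases}\pm[q+u',v]&\text{if }Wu\cap K(q)=\{u'\},\\ 0&\text{if }Wu\cap K(q)=\emptyset.\end{cases}\]
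\end{prop}
\begin{proof}
Let $q\in Q(p_k)$. Since $\Delta^la_u$ is central, $a_u*[q,v]=\theta\otimes v$, where
\[\theta=w_q\,\Delta^la_u\,\ol b(q,q^\circ)\in\ol\Ccal(p_{k+l},q^\circ).\]
An element of the support of $\theta$ has the form $w_qt_{-\mu'}g$, where $u'=(\mu',l)\in Wu$ and $g$ lies in the support of $b(q,q^\circ)$. Its height is
\[\phi(p_{k+l}-w_qt_{-\mu'}go)=\phi(q-go+u')\le\phi(q-go)+\phi(u)\le t.\]
The last inequality is Lemma \ref{height} applied to $w_qg\le w_q$, and it is strict unless $g=1$. If $g=1$, the first inequality is strict unless $u'\in K(q)$. With Corollary \ref{lower}, this proves the second case.

Suppose that $u'\in K(q)$, and put $q'=q+u'$. Both $q-o$ and $q'-o$ are interior to $K(q)$, so no local wall separates $q$ from $q'$. Hence
\[q'\in Q(p_{k+l}),\qquad (q')^\circ=q^\circ,\qquad w_{q'}=w_qt_{-\mu'},\qquad\phi(q'-o)=t.\]
The linear part of a root or matter form does not change sign on $K(q)$. So each such form is monotone along the broken line from $o$ through $q$ to $q'$. Thus no wall separates $q$ from both $q^\circ$ and $q'$, and
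\[\varepsilon(q',q^\circ)=\varepsilon(q',q)\,\varepsilon(q,q^\circ).\]
By Lemmas \ref{basis} and \ref{count}, the only term of $\theta$ of height $t$ is therefore $\pm w_{q'}\ol\varepsilon(q',q^\circ)$. This is also the only term of height $t$ in $\pm w_{q'}\ol b(q',q^\circ)$, whose other terms have smaller height. Apply Corollary \ref{lower} to the difference.
\end{proof}

\subsection{A free resolution}
Choose one primitive generator $u=(\mu,l)$ from each $W$-orbit of rays of $\Sigma$ of nonnegative level. By Lemma \ref{fan}, $l\in\{0,1\}$. Let $S=\C[Z_u]$ be the polynomial ring with one variable for each of these, graded by $\deg Z_u=l$. Say that there are $N$ variables, of which $N_1$ have degree $1$. The homomorphism $Z_u\mapsto a_u$ makes $\Mbb=\bigoplus_k\Mbb_k$ a graded $S$-module.

\begin{prop}\label{resolution}
The $S$-module $\Mbb$ is finitely generated of dimension $n+1$. It has a graded free resolution of length at most $N-n-1$ in which all generators have degree less than $N_1$.
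\end{prop}
\begin{proof}
Rescale $\phi$ so that all $\phi(u)$ and $\phi(q-o)$ are integers. Filter $S$ by giving $Z_u$ the weight $\phi(u)$. By Proposition \ref{leading}, $G$ makes $\Mbb$ a filtered $S$-module, and $\gr^G\Mbb=\bigoplus_{q\in Q}V_q$.

Fix a maximal cone $K$ of the form $K(q)$. Let $u_0,\dots,u_n$ be its ray generators, and let $N_1(K)$ of them have level $1$. Since $c\le1$, an integer level greater than $-c$ is nonnegative. So the points $q\in Q$ with $K(q)=K$ are exactly the points of $Wp_0+\Z^{n+1}$ interior to $o+K$. Each of them is uniquely of the form $q_0+\sum n_iu_i$, where $n_i\in\Z_{\ge0}$ and
\[q_0\in(Wp_0+\Z^{n+1})\cap\Big(o+\sum_{i=0}^n(0,1]\,u_i\Big).\]
There are finitely many such $q_0$, and their levels are at most $N_1(K)-c<N_1(K)$.

Let $0\ne v\in V_{q_0}$. By Proposition \ref{leading}, the submodule of $\gr^G\Mbb$ generated by $[q_0,v]$ has the basis $\{[q_0+\sum n_iu_i,v]\}$. It is isomorphic to
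\[S/(Z_u\mid Wu\cap K=\emptyset),\]
a polynomial ring in $n+1$ variables. As $K$ and $q_0$ vary, and $v$ runs over a basis, these finitely many submodules give a direct sum decomposition of $\gr^G\Mbb$. Each has a Koszul resolution of length $N-n-1$. The generators of this resolution have degree less than $N_1(K)+(N_1-N_1(K))=N_1$.

The filtration $G$ is exhaustive, bounded below and compatible with the grading by $k$. Lifting generators step by step, we lift the resolution of $\gr^G\Mbb$ to a free resolution of $\Mbb$ with the same ranks and degrees. In particular, $G$ is a good filtration, and $\dim\Mbb=\dim\gr^G\Mbb=n+1$.
\end{proof}

\begin{coro}\label{CM}
The $\Abb$-module $\Mbb$ is finitely generated and Cohen--Macaulay, and all its associated primes have dimension $n+1$. If $\wt\Mbb$ is the associated sheaf on $\Hilb$, then $R\Gamma(\wt\Mbb(k))=\Mbb_k$ for all $k\ge0$.
\end{coro}
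\begin{proof}
By the Auslander--Buchsbaum formula, $\Mbb$ has depth at least $n+1$ at every maximal ideal of $S$ in its support. The ring $\Abb/\Ann\Mbb\subset\End_S\Mbb$ is finite over $S$. So the same depth bound, and the equality $\dim\Mbb=n+1$, hold over $\Abb$. This proves the first statement.

Let $S_+$ and $\Abb_+$ be the ideals of elements of positive degree. By the same finiteness, $S_+\Abb$ and $\Abb_+$ have the same radical modulo $\Ann\Mbb$. So $H^i_{\Abb_+}(\Mbb)=H^i_{S_+}(\Mbb)$. The local cohomology $H^\bullet_{S_+}(S)$ lives in degrees at most $-N_1$. Hence every term of the resolution in Proposition \ref{resolution} has local cohomology only in negative degrees. It follows that $H^i_{\Abb_+}(\Mbb)_k=0$ for all $i$ and all $k\ge0$, which is the second statement.
\end{proof}

\section{The Procesi bundle}\label{sec:procesi}
\subsection{Recollections}
We use the following facts. The first is Haiman's theorem that the isospectral Hilbert scheme is Gorenstein \cite{haiman1}. The second is from \cite{bkr,haiman2}, and the third is from \cite[\S3 and \S7]{bl}.
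\begin{enumerate}[(P1)]
\item The sheaf of algebras $\Pcal$ associated to $\bigoplus_l\C[x,y]A^l$ is locally free of rank $n!$. One has $\e\Pcal=\Ocal$ and $\e_-\Pcal=\Ocal(1)$, and the pairing $(f,g)\mapsto\e_-(fg)$ is perfect. Thus $\Pcal^\vee(1)\cong\Pcal\otimes\sign$.
\item The equivalence $\Psi$ sends $\Pcal$ to the free $\C[x,y]\rtimes W$-module of rank one, and $H^0(\Pcal)=\C[x,y]$.
\item One has $H^i(\Pcal\otimes\Pcal)=0$ for $i>0$, and the map $H^0(\Pcal)\otimes H^0(\Pcal)\to H^0(\Pcal\otimes\Pcal)$ is surjective.
\end{enumerate}

\begin{lem}\label{procesi}
Let $\Fcal=\e\wt\Mbb$. There is a $\C[x,y]\rtimes W$-linear isomorphism $\Pcal^\vee\otimes\Fcal\cong\wt\Mbb$ compatible with the bigradings.
\end{lem}
\begin{proof}
Let $0\neq a\in A^1$ be bihomogeneous, and let $U\subset\Hilb$ be the affine open set where it does not vanish. Inside $\C(x,y)$ we have
\[\Ocal(U)=\bigcup_la^{-l}A^l,\qquad\Pcal(U)=\C[x,y]\,\Ocal(U).\]
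By (P1), the pairing $(f,g)\mapsto\e(fg)$ identifies $\Pcal^\vee(U)$ with $a^{-1}\Pcal(U)$.

The space $\wt\Mbb(U)=\Mbb[a^{-1}]_0$ is a module over the subring $\bigcup_l(\Delta a)^{-l}B_l$ of $\C(x,y)\rtimes W$. This subring contains $\Pcal(U)$ and $a^{-1}\e$, so it contains
\[\Ecal=\Pcal^\vee(U)\,\e\,\Pcal(U).\]
Since the pairing is perfect, the faithful action on $\C(x,y)$ identifies $\Ecal$ with $\End_{\Ocal(U)}\Pcal^\vee(U)$. In particular, $\Ecal$ contains $1$ and $\e$, and
\[\Ecal\e=\Pcal^\vee(U)\e,\qquad\e\Ecal\e=\Ocal(U)\e,\qquad\Ecal\e\Ecal=\Ecal.\]
By Morita theory, $f\otimes v\mapsto(f\e)v$ is an isomorphism $\Pcal^\vee(U)\otimes_{\Ocal(U)}\e\wt\Mbb(U)\to\wt\Mbb(U)$. The formula does not involve $a$, so these isomorphisms glue. They respect the $B_0$-action and the bigrading.
\end{proof}

\subsection{Proof of Theorem \ref{general}}
Part (1) is Corollary \ref{CM}. It shows that each $\gr\Lbb_k$ is finitely generated over $A^0$. By Lemma \ref{induced} the filtration has an adapted basis, so it is bounded below and good. Part (2) follows from Corollary \ref{CM} and Lemma \ref{procesi}.

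For (3), put $\Gcal=\Fcal(k)$. By (2), $\Psi(\Gcal)$ is a module. Choose a finite resolution of it by finitely generated projective modules, beginning with a free one. By (P2), this gives an exact sequence
\[0\to\Qcal_d\to\dots\to\Qcal_0\to\Gcal\to0,\]
where $\Qcal_0$ is a sum of copies of $\Pcal$ and every $\Qcal_i$ is a summand of such a sum. By (P3), the sheaves $\Pcal\otimes\Qcal_i$ are acyclic, and both maps in
\[H^0(\Pcal)\otimes H^0(\Qcal_0)\to H^0(\Pcal\otimes\Qcal_0)\to H^0(\Pcal\otimes\Gcal)\]
are surjective. So $H^0(\Pcal\otimes\Gcal)$ is generated over $\C[x,y]$ by its invariant part $H^0(\Gcal)$. By (P1) and (2), $H^0(\Pcal\otimes\Gcal)\otimes\sign\cong\Mbb_{k+1}$. Therefore
\begin{equation}\label{generation}
\Mbb_{k+1}=\C[x,y]\,\e_-\Mbb_{k+1}.
\end{equation}
Since $\iota:\e\Lbb_k\to\e_-\Lbb_{k+1}$ is an isomorphism of filtered spaces, induction on $j$ gives
\[F_j\Lbb_{k+1}=\sum_iF_i\Hbb_{c+k+1}\cdot\iota(F_{j-i}\e\Lbb_k).\]
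This is (3). \qed

\section{Finishing the proof of the main theorem}\label{sec:finish}
$\spadesuit$ In this section $c=m/n$ with $0<m<n$ coprime to $n$, and $\Lbb_k=\Lrm_{c+k}\otimes\C[X]$. By \eqref{shiftL}, these are the shifts of the simple module $\Lbb_0$. We give $\Lrm_{c+k}=\Lbb_k/X\Lbb_k$ the quotient filtration $F$. The map $\iota$ commutes with $X$, so it descends to these quotients.

\subsection{The power filtration}
Let $\mfrak=\C[\hfrak]^W_+$, so that $F_j^\afrak$ is the annihilator of $\mfrak^{j+1}$. We recall some standard facts; see \cite{beg} and \cite[\S\S2--3]{ma}. The module $\Lrm_{c+k}$ is the quotient of $\C[\hfrak]$ by the kernel of the Dunkl form, for which $f(x)$ is adjoint to $f(y)$. Its Euler weights range from $-d_k$ to $d_k$, where $d_k=(m+kn-1)(n-1)/2$. The Euler element is a commutator of quadratic invariants in $x$ and in $y$, so it commutes with $\iota$. The Fourier transform is a $W$-equivariant automorphism of $\Lrm_{c+k}$ which negates weights and exchanges $x$ and $y$ up to sign. It therefore carries $(\afrak^{j+1})^\perp$ to $F^\afrak_j$, so our definition of $F^\afrak$ agrees with that of \cite{ma}.

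Write $\e\Lrm_{c+k}[d]$ for the subspace of $\e\Lrm_{c+k}$ of weight $d_k-d$, and put
\[\mathcal I(d)=\Big\{I\in\Z_{\ge0}^{n-1}\ \Big|\ \sum_{i=1}^{n-1}(i+1)I_i=d\Big\},\qquad|I|=\sum I_i.\]
By the facts above, $F_j^\afrak\e\Lrm_{c+k}[d]$ is dual to a quotient of the degree $d$ part of $\C[\hfrak]^W/\mfrak^{j+1}$. The ring $\C[\hfrak]^W$ is free on generators of degrees $2,\dots,n$. Hence
\begin{equation}\label{bound}
\dim F^\afrak_j\e\Lrm_{c+k}[d]\le\#\{I\in\mathcal I(d)\mid |I|\le j\},\qquad\dim\e\Lrm_{c+k}[d]\le\#\mathcal I(d).
\end{equation}

\subsection{The punctual Hilbert scheme}
Let $Z\subset\Hilb$ be the locus of subschemes supported at the origin. It is irreducible of dimension $n-1$ \cite{briancon}. Let $\pfrak\subset\Abb$ be its homogeneous prime ideal.

\begin{lem}\label{punctual}
The element $X$ acts injectively on $\Mbb$, and $\Mbb':=\Mbb/X\Mbb=\bigoplus_k\gr^F\Lrm_{c+k}$. The module $\Mbb'$ is Cohen--Macaulay of dimension $n$, and $\pfrak$ is its only associated prime.
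\end{lem}
\begin{proof}
The support of $\gr\Lbb_k$ does not depend on the good filtration. Using the trivial filtration, we see that it is the line $x_1=\dots=x_n$, $y=0$. The preimage of this line in $\Hilb$ is $Z\times\C$. So $\Mbb$ is supported on the cone over $Z\times\C$, which is irreducible of dimension $n+1$. By Corollary \ref{CM}, the ideal of this cone is the only associated prime of $\Mbb$. It does not contain $X$, so $X$ acts injectively.

It follows that $\gr(\Lbb_k/X\Lbb_k)=\Mbb_k/X\Mbb_k$, and that $\Mbb'$ is Cohen--Macaulay of pure dimension $n$. Its support lies in the cone over $Z$, which is irreducible of dimension $n$.
\end{proof}

Let $\delta=\prod_{i<j}(x_i-x_j)$. For $1\le i\le n-1$, let $\delta_i\in A^1$ be the determinant obtained from the Vandermonde matrix by replacing the column $(x_j^i)_j$ with $(y_j)_j$. The section $\delta$ does not vanish at the points
\[(x^n,\ y-t_1x-\dots-t_{n-1}x^{n-1})\in Z,\]
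and $\delta_i/\delta=\pm t_i$ there by Cramer's rule. So $\delta,\delta_1,\dots,\delta_{n-1}$ are algebraically independent modulo $\pfrak$. In particular, $\delta*$ is injective on $\Mbb'$.

By \eqref{interpolation}, we can write $\delta=\sum f_\nu\e g_\nu$ with $f_\nu,g_\nu\in\C[x]$. Define
\[T=\sum_\nu f_\nu\,\iota\,g_\nu:\Lrm_{c+k}\to\Lrm_{c+k+1}.\]

\begin{lem}\label{strict}
The map $T$ is injective and satisfies $T^{-1}F_j=F_j$ and $T^{-1}F^\afrak_j=F^\afrak_j$. It sends $\e\Lrm_{c+k}[d]$ into $\e\Lrm_{c+k+1}[d]$.
\end{lem}
\begin{proof}
The map $T$ preserves $F$, and $\gr T=\delta*$ is injective. So $T$ is injective and $T^{-1}F_j=F_j$. By Lemma \ref{shift}, $T$ commutes with $\mfrak$. Together with injectivity, this gives the claim for $F^\afrak$. On invariants, $T=\sum f_\nu\e(g_\nu)\iota=\delta\iota$. This takes values in invariants and raises the weight by $n(n-1)/2=d_{k+1}-d_k$.
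\end{proof}

\subsection{The identity $F=F^\afrak$}
Let $v_0$ span $\e\Lrm_c[0]$. Shift the grading of $V$ so that $v_0\in F_0\setminus F_{-1}$, and let $\ol v_0\in\Mbb'_0$ be its symbol.

\begin{prop}\label{identify}
One has $F=F^\afrak$ on $\Lrm_{c+k}$ for all $k\ge0$. Moreover, $Y$ acts by zero on $\Mbb'$.
\end{prop}
\begin{proof}
First consider $\e\Lrm_{c+k}[d]$ with $k\ge d$. For $I\in\mathcal I(d)$, put
\[\ol v_I=\big(\delta^{k-|I|}\delta_1^{I_1}\cdots\delta_{n-1}^{I_{n-1}}\big)*\ol v_0\ \in\ \gr^F_{|I|}\e\Lrm_{c+k}[d].\]
By Lemma \ref{punctual}, the annihilator of $\ol v_0$ lies in $\pfrak$. So the $\ol v_I$ are linearly independent. By \eqref{bound}, they form a basis of $\gr^F\e\Lrm_{c+k}[d]$.

Each $\delta_i$ has the form $\sum_jh_j(x)(y_j-y_1)$. Reading this expression in the Cherednik algebra, we lift $\delta_i*$ on invariants to the operator $\e\sum_jh_j(x)(y_j-y_1)\,\iota$. We lift $\delta*$ to $\delta\iota$. Applying these operators to $v_0$ gives a lift $v_I$ of $\ol v_I$.

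The operator $\iota$ and the algebra $\C[x]\rtimes W$ commute with $\mfrak$, so they preserve $F^\afrak$. The commutator of $y_j-y_1$ with an element of $\mfrak$ lies in $\C[x]$, so $y_j-y_1$ raises the index of $F^\afrak$ by at most one. (This is the argument for the easy inclusion in \cite[\S4]{ma}.) Since $\mfrak v_0=0$, we get $v_I\in F^\afrak_{|I|}$. The $v_I$ with $|I|\le j$ form a basis of $F_j\e\Lrm_{c+k}[d]$. So this space lies in $F_j^\afrak\e\Lrm_{c+k}[d]$, and \eqref{bound} forces equality.

Applying powers of $T$ and Lemma \ref{strict}, we conclude that $F=F^\afrak$ on $\e\Lrm_{c+k}$ for every $k\ge0$.

Now let $F'$ be either of the two filtrations, and let $v\in\Lrm_{c+k}$. We claim that
\[v\in F'_j\iff\e gv\in F'_j\text{ for all }g\in\C[x].\]
The forward implication is clear. Conversely, the condition on the right gives $Tv=\sum f_\nu\iota(\e g_\nu v)\in F'_j$, and Lemma \ref{strict} applies. So each filtration is determined by its restriction to the invariants, and $F=F^\afrak$.

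Finally, $Y\ol v_0$ lies in $\gr\e\Lrm_c[1]$, which is zero because $\mathcal I(1)$ is empty. For $v\in\e\Mbb'$, the first paragraph shows that $\delta^k*v\in\Abb*\ol v_0$ for large $k$. Since $\delta*$ is injective, $Yv=0$. For arbitrary $v\in\Mbb'$, we then have $\delta*Yv=\sum f_\nu\ol\iota(Y\e g_\nu v)=0$, so again $Yv=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Part (1) follows from Lemma \ref{punctual} and Proposition \ref{identify}.

For (2), the sheaf $\Fcal$ of Theorem \ref{main} fits into the exact sequence
\[0\to\e\wt\Mbb\xrightarrow{\ X\ }\e\wt\Mbb\to\Fcal\to0.\]
Tensor it with $\Pcal^\vee(k)$ and take cohomology. By Theorem \ref{general}(2), the first two terms have no higher cohomology and have global sections $\Mbb_k$. So the third has no higher cohomology and has global sections $\Mbb_k/X\Mbb_k=\gr\Lrm_{c+k}$.

For (3), both $X$ and $Y$ act by zero on $\Mbb'$. So \eqref{generation} shows that $\gr\Lrm_{c+k+1}$ is generated over $\C[\hfrak\oplus\hfrak^*]$ by its sign part. The map $\iota:\e\Lrm_{c+k}\to\e_-\Lrm_{c+k+1}$ is an isomorphism of filtered spaces, and (3) follows as before.

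By (3), $\Fcal(k)$ is the Gordon--Stafford sheaf of the filtered module $(\e\Lrm_{c+k},F^\afrak)$. Ma shows that $F^\afrak$ is the Hodge filtration, and that the corresponding Gordon--Stafford sheaf is $\Fcal_{c+k}$ \cite[Corollary 7.4]{ma2}. So (2) is Conjecture \ref{maconj}, up to the normalization of the gradings. \qed

\medskip
To recover Theorem \ref{mathm}, note that $F^\afrak$ is trivial on $\Lrm_{1/n}$. The flip $\e\Lrm_{m/n}\cong\e\Lrm_{n/m}$ of \cite{cee} matches the actions of the power sums up to nonzero scalars, so it preserves $F^\afrak$. By (3), the shift preserves $F^\afrak$ as well. Hence $F^\afrak$ is the inductive filtration built from the order filtration. The reindexing of \cite[\S3]{ma} turns this identity into $F^\alg=F^\ind$.

\begin{thebibliography}{GORS}
\bibitem[BEG]{beg} Y. Berest, P. Etingof and V. Ginzburg, \emph{Finite-dimensional representations of rational Cherednik algebras}, Int. Math. Res. Not. (2003), no. 19, 1053--1088.
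\bibitem[BE]{be} R. Bezrukavnikov and P. Etingof, \emph{Parabolic induction and restriction functors for rational Cherednik algebras}, Selecta Math. 14 (2009), 397--425.
\bibitem[BHM]{bhm} P. Boixeda Alvarez, T. Hameister and X. Ma, \emph{Affine Springer fibers, Cherednik algebra modules and Hilbert schemes: torus link case}, arXiv:2611.14190.
\bibitem[BL]{bl} P. Boixeda Alvarez and I. Losev, \emph{Affine Springer fibers, Procesi bundles, and Cherednik algebras}, arXiv:2104.09543.
\bibitem[BFN]{bfn} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018), 1071--1147.
\bibitem[Br]{briancon} J. Brian\c{c}on, \emph{Description de $\mathrm{Hilb}^n\C\{x,y\}$}, Invent. Math. 41 (1977), 45--89.
\bibitem[BKR]{bkr} T. Bridgeland, A. King and M. Reid, \emph{The McKay correspondence as an equivalence of derived categories}, J. Amer. Math. Soc. 14 (2001), 535--554.
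\bibitem[CEE]{cee} D. Calaque, B. Enriquez and P. Etingof, \emph{Universal KZB equations: the elliptic case}, Progr. Math. 269, Birkh\"auser, 2009, 165--266.
\bibitem[GS]{gs} I. Gordon and J. T. Stafford, \emph{Rational Cherednik algebras and Hilbert schemes}, I, Adv. Math. 198 (2005), 222--274; II, Duke Math. J. 132 (2006), 73--135.
\bibitem[GKM]{gkm} M. Goresky, R. Kottwitz and R. MacPherson, \emph{Purity of equivalued affine Springer fibers}, Represent. Theory 10 (2006), 130--146.
\bibitem[GKO]{gko} E. Gorsky, O. Kivinen and A. Oblomkov, \emph{The affine Springer fiber--sheaf correspondence}, arXiv:2204.00303.
\bibitem[GORS]{gors} E. Gorsky, A. Oblomkov, J. Rasmussen and V. Shende, \emph{Torus knots and the rational DAHA}, Duke Math. J. 163 (2014), 2709--2794.
\bibitem[GSV]{gsv} E. Gorsky, J. Simental and M. Vazirani, \emph{From representations of the rational Cherednik algebra to parabolic Hilbert schemes via the Dunkl--Opdam subalgebra}, arXiv:2004.14873.
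\bibitem[H1]{haiman1} M. Haiman, \emph{Hilbert schemes, polygraphs and the Macdonald positivity conjecture}, J. Amer. Math. Soc. 14 (2001), 941--1006.
\bibitem[H2]{haiman2} M. Haiman, \emph{Vanishing theorems and character formulas for the Hilbert scheme of points in the plane}, Invent. Math. 149 (2002), 371--407.
\bibitem[KK]{kk} B. Kostant and S. Kumar, \emph{The nil Hecke ring and cohomology of $G/P$ for a Kac--Moody group $G$}, Adv. Math. 62 (1986), 187--237.
\bibitem[M1]{ma} X. Ma, \emph{Rational Cherednik algebras and knot invariants: filtrations}, arXiv:2402.18770.
\bibitem[M2]{ma2} X. Ma, \emph{From Cherednik algebras to torus knot homology via cuspidal $D$-modules}, arXiv:2407.00971.
\bibitem[W1]{webster1} B. Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\bibitem[W2]{webster2} B. Webster, \emph{Representation theory of the cyclotomic Cherednik algebra via the Dunkl--Opdam subalgebra}, arXiv:1609.05494.
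\end{thebibliography}
\end{document}
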